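# Finite-time blow-up for the three-dimensional cubic hyperbolic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $i\partial_tu+\partial_{x_1}^2u+\partial_{x_2}^2u-\partial_z^2u+|u|^2u=0$ on $\mathbb R^3$ has Schwartz solutions that blow up in finite time. Thus normal dispersion does not always arrest collapse, and the global existence problem posed by Dumas, Lannes and Szeftel has a negative answer in dimension three. The set of values of $z$ at which the solution becomes singular can be any nonempty compact set. The same proof gives blow-up for the quintic hyperbolic equation on $\mathbb R^2$.

## 1. Introduction

The equation
$$i\partial_tu+\partial_{x_1}^2u+\partial_{x_2}^2u-\partial_z^2u+|u|^2u=0,\qquad (x,z)\in\mathbb R^2\times\mathbb R, \tag{1.1}$$
models a laser pulse in a Kerr medium with normal group velocity dispersion. Its energy is indefinite, and the usual virial argument for blow-up fails. Dumas, Lannes and Szeftel describe the existence of blow-up as "widely open" and ask for a proof that solutions are global in dimensions two and three [DLS, Open Problem 6]. See also the survey [SaW].

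**Previous results.** Ghidaglia and Saut developed the local and small-data theory and excluded localized travelling waves [GS1, GS2]. Formal and numerical studies indicate that pulses split instead of collapsing [BR, FMP].

Solutions independent of $z$ can blow up, but they have infinite mass; see [CF] for other special solutions outside $H^1$. Dispersive blow-up [BPSS] is a pointwise singularity of a rough solution that continues to exist, and it does not arise from Schwartz data.

For elliptic equations, lower-dimensional blow-up has been placed on circles by means of rotational symmetry [R, HR, Z]. To my knowledge, no finite-time breakdown of a Schwartz solution of a hyperbolic NLS with power nonlinearity on $\mathbb R^n$ was known.

**The result.** Let $(d,p)=(2,3)$ or $(1,5)$, let $f(u)=|u|^{p-1}u$, and let $m\ge1$. Let $\mathcal A=\sum a_{kl}\partial_{z_k}\partial_{z_l}$ have arbitrary real constant coefficients. We consider
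$$\mathcal R(u):=i\partial_tu+\Delta_xu+\mathcal Au+f(u)=0,\qquad (x,z)\in\mathbb R^d\times\mathbb R^m. \tag{1.2}$$

**Theorem 1.** *Let $E\subset\mathbb R^m$ be nonempty and compact. There are $T_0>0$ and a solution $u\in C([-T_0,0);\mathcal S(\mathbb R^{d+m}))$ of (1.2) with the following properties as $t\uparrow0$.*

1. $\displaystyle \|u(t)\|_{L^\infty}\approx\inf_{z\in E}|u(t,0,z)|\approx\Big(\frac{\log\log(1/|t|)}{|t|}\Big)^{d/4}$.
2. $\|\nabla_xu(t)\|_{L^2}=|t|^{-1/2+o(1)}$.
3. *For every $r>0$, $u$ and all its derivatives remain bounded on $\{\operatorname{dist}(z,E)\ge r\}$.*

In particular, (1.1) has Schwartz solutions that blow up in $H^1$ and in $L^\infty$. By scaling, their mass can be arbitrarily small. The theorem also gives blow-up for $iu_t+u_{xx}-u_{zz}\pm|u|^4u=0$ on $\mathbb R^2$; the two signs are exchanged by conjugating and swapping $x$ and $z$. We make no claim about stability, or about the cubic equation on $\mathbb R^2$.

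The main quoted input is the existence of a log-log solution of the mass-critical equation on $\mathbb R^d$. For $d=2$, that published theory uses a spectral property whose proof in [FMR] is numerically assisted. We use no further numerical input.

**Method.** Our use of a passive variable is loosely inspired by Shen and Wang [ShW]. They use exact solutions on which the hyperbolic dispersion vanishes. The equation then becomes a family of ODEs indexed by a passive variable, and the separation of neighbouring fibres gives norm inflation. They also show, in the Wiener algebra, that the dispersionless flow approximates the true flow for times much smaller than (frequency)$^{-2}$.

We take $z$ as the passive variable, and the mass-critical NLS in $x$ as the fibre equation. Let $U$ be a log-log solution that blows up at $t=0$. Each delayed copy $U(t-\delta,x)$ solves (1.2) exactly. We join these copies into an infinite staircase in $z$, with delays $\delta_j\downarrow0$ as $z$ approaches $E$. Put
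$$\ell(\tau)=\log\frac1\tau,\qquad K(\tau)=\exp\frac{\ell(\tau)}{(\log\ell(\tau))^{3/2}} .$$
With $\ell=\ell(\delta)$ and $K=K(\delta)$, one step lowers the delay $\delta$ by $\delta/K$ across a layer of width $K^{-2}$. There are two time regimes.

* For $|t|\le K^{-5}$, the dispersion in $z$ is perturbative. We remove the error of the step using a sharp bound for the flow linearized at $U$. That bound loses only $\exp(C\ell/(\log\ell)^2)=K^{o(1)}$.
* For $|t|\ge K^{-5}$, the error is $\delta^{1-o(1)}$. Transverse instabilities amplify it by at most $\exp(C\ell/(\log\ell)^{1/2})=\delta^{-o(1)}$.

We then solve backward from the singular time, following Merle [M]. Lifting a lower-dimensional singularity has a parabolic precedent in [CMR]. Blow-up on prescribed compact sets was obtained for a non-conservative Schrödinger equation in [CHM].

## 2. The log-log solution

Write $\langle g,h\rangle=\operatorname{Re}\int\bar gh$ and $\Lambda=\frac d2+y\cdot\nabla$. For $d=1$, "radial" means even. We write $f'(u)$ for the real-linear differential of $f$. Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^p=0$ on $\mathbb R^d$, and let
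$$L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.$$

**Fact A** ([W, K]; see also [RS]). *The operator $L_+:H^2_{\rm rad}\to L^2_{\rm rad}$ is invertible, and its inverse preserves radial Schwartz functions. Put $P_1=L_+^{-1}(|y|^2Q/4)$. For radial $g=g_1+ig_2$,*
$$H(g):=\langle L_+g_1,g_1\rangle+\langle L_-g_2,g_2\rangle\ge c\|g\|_{H^1}^2-C\big(\langle g_1,Q\rangle^2+\langle g_1,|y|^2Q\rangle^2+\langle g_2,P_1\rangle^2\big).$$

**Fact B** (Merle–Raphaël [MR1, MR2], in the bootstrap form of [PR, CR]). *For small $b>0$ there are real radial functions $\widetilde P_b$ such that*
$$\Delta\widetilde P_b-\widetilde P_b+\tfrac{b^2}4|y|^2\widetilde P_b+\widetilde P_b^{\,p}=0\quad\text{on }|y|\le1/b,$$
*and $e^{c|y|}\partial^\alpha(\widetilde P_b-Q)\to0$ uniformly as $b\to0$, for $|\alpha|\le2$.*

*For some small $T>0$ there is a radial solution $U\in C([-2T,0);\mathcal S(\mathbb R^d))$ of $iU_t+\Delta U+f(U)=0$ of the form*
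$$U(t,x)=\lambda^{-d/2}e^{i\gamma}V(t,x/\lambda),\qquad V=e^{-ib|y|^2/4}\widetilde P_b+\varepsilon,$$
*where $\lambda,b,\gamma$ are $C^1$ functions of $t$. With $s(t)=1+\int_{-2T}^t\lambda^{-2}$,*
$$b\approx\frac1{\log\ell(|t|)},\qquad \lambda^2\approx b|t|, \tag{2.1}$$
$$\|\nabla\varepsilon\|_2+|\lambda_s/\lambda+b|+|b_s|+|\gamma_s-1|\lesssim e^{-c/b}. \tag{2.2}$$

The profiles and modulation estimates are Proposition 1 and Lemma 5 of [MR2], recalled in [F, §1]. The pointwise-in-time bound on $\int|\nabla\varepsilon|^2+|\varepsilon|^2e^{-|y|}$ is part of the bootstrap in [PR, CR], recalled in [FSZ, §2]. The admissible data form an open subset of $H^1$ containing radial functions, so we may take them radial and Schwartz. Both properties persist, and the translation parameter then vanishes.

We shrink $T$ when necessary. In particular $K\ge2$ is decreasing on $(0,2T]$. Note that $\ell^C\ll K\ll\tau^{-1/C}$ as $\tau\to0$, for every $C$. By (2.1), with $\ell=\ell(|t|)$,
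$$s(t)\lesssim\ell\log\ell,\qquad |t|^{-1}\lesssim e^{s(t)},\qquad \lambda(t')\gtrsim\lambda(t)\ \text{ for }t'\le t. \tag{2.3}$$
Mass conservation and (2.2) give $\|V\|_{H^1}\lesssim1$.

We replace $\widetilde P_b$ by a polynomial in $\beta=b^2$. By successively inverting $L_+$, choose real radial Schwartz functions $P_k$ such that $P=Q+\sum_{k=1}^{15}\beta^kP_k$ satisfies
$$\Delta P-P+\tfrac\beta4|y|^2P+P^p=O(\beta^{16}). \tag{2.4}$$
The right side is a polynomial in $\beta$ with Schwartz coefficients. Set
$$G=e^{-ib|y|^2/4},\qquad Q_b=GP,\qquad \|g\|_*=\|g\|_\infty+\|\nabla g\|_{d+1}.$$
Then $\|\cdot\|_*$ is an algebra norm, and $\|gh\|_{H^1}\lesssim\|g\|_*\|h\|_{H^1}$.

**Lemma 2.** *We have $\|V-Q_b\|_*\lesssim b^{10}$. In particular,*
$$\|U(t)\|_\infty\approx|U(t,0)|\approx\lambda^{-d/2},\qquad\|U(t)\|_\infty^{p-1}\approx\lambda^{-2}.$$

*Proof.* Let $h=\widetilde P_b-P$. On $|y|\le b^{-1/2}$, subtracting the two profile equations gives $|L_+h|\le o(1)|h|$ up to an $L^2$ error $O(b^{32})$. On $|y|\ge b^{-1/2}$, uniform rapid decay makes $L_+h$ and $yh$ smaller in $L^2$ than any power of $b$. Fact A gives $\|h\|_{H^2}\lesssim b^{32}$, and then $\|\nabla(Gh)\|_2\lesssim b^{32}$. So $e=V-Q_b$ satisfies
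$$\|e\|_2\lesssim1,\qquad\|\nabla e\|_2\lesssim b^{32}.$$
For $d=1$ this suffices, since $\|e\|_\infty^2\lesssim\|e\|_2\|e'\|_2$.

For $d=2$ we have $\|\nabla f(U)\|_{4/3}\lesssim\|U\|_8^2\|\nabla U\|_2\lesssim\lambda^{-5/2}$. Also $\lambda(t')^2\gtrsim b(t)|t'|$ for $t'\le t$. The dispersive estimate therefore gives
$$\|\nabla U(t)\|_4\lesssim1+\int_{-2T}^t(t-t')^{-1/2}\lambda(t')^{-5/2}dt'\lesssim b^{-5/4}|t|^{-3/4}\approx b^{-1/2}\lambda^{-3/2}.$$
Hence $\|\nabla e\|_4\lesssim b^{-1/2}$. By interpolation,
$$\|\nabla e\|_3\le\|\nabla e\|_2^{1/3}\|\nabla e\|_4^{2/3}\lesssim b^{31/3},\qquad \|e\|_3\lesssim\|e\|_2^{2/3}\|\nabla e\|_2^{1/3}\lesssim b^{32/3}.$$
Finally, $W^{1,3}(\mathbb R^2)\subset L^\infty$. ∎

## 3. Sharp growth of the linearized flow

Let $S(t,t')$ be the propagator of $iw_t+\Delta w+f'(U)w=0$ on radial functions. Put $\|w\|_t=\|w\|_2+\lambda(t)\|\nabla w\|_2$. The next estimate says that no solution grows much faster than $\partial_tU$.

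**Proposition 3.** *For $-2T\le t'\le t<0$,*
$$\|S(t,t')g\|_t\lesssim K(|t|)^{1/10}\,\frac{|t'|}{|t|}\,\|g\|_{t'} .$$

*Proof.* It suffices to treat radial Schwartz solutions $w$. Write $w=\lambda^{-d/2}e^{i\gamma}v(s,x/\lambda)$, so that $\|w\|_t\approx\|v\|_{H^1}$. In this proof, $\mathcal O$ denotes a scalar or an $H^1$ function of size $O(b^{10}\|v\|_{H^1})$. By (2.2) and Lemma 2,
$$v_s=\mathcal Mv-\mu\Lambda v+\mathcal O,\qquad \mathcal Mv=i(\Delta v-v+f'(Q_b)v)-b\Lambda v, \tag{3.1}$$
where $\mu=-\lambda_s/\lambda-b=O(b^{10})$. The form $\omega(g,h)=\langle ig,h\rangle$ satisfies $\omega(\mathcal Mg,h)=-\omega(g,\mathcal Mh)$.

*Step 1: four modes.* For real $g_1,g_2$, a direct computation gives
$$\mathcal M\big(G(g_1+ig_2)\big)=G\big(L_-^\beta g_2-iL_+^\beta g_1\big),$$
where
$$L_+^\beta=-\Delta+1-\tfrac\beta4|y|^2-pP^{p-1},\qquad L_-^\beta=-\Delta+1-\tfrac\beta4|y|^2-P^{p-1}.$$
Use (2.4), and its derivatives with respect to scaling and to $\beta$. Up to Schwartz errors $O(b^{30})$, they give
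$$L_-^\beta P=0,\quad L_-^\beta(|y|^2P)=-4\Lambda P,\quad L_+^\beta\Lambda P=-2P+\beta|y|^2P,\quad L_+^\beta\partial_\beta P=\tfrac14|y|^2P.$$
Define
$$Z_1=G\Lambda P,\quad Z_2=G\partial_\beta P,\quad Z_3=iGP,\quad Z_4=\tfrac i4G|y|^2P.$$
These functions and their $b$-derivatives are bounded in $\mathcal S$. Up to the same errors,
$$\mathcal MZ_1=2Z_3-4b^2Z_4,\quad\mathcal MZ_2=-Z_4,\quad\mathcal MZ_3=0,\quad\mathcal MZ_4=-Z_1. \tag{3.2}$$

At $b=0$ we have $\omega(Z_1,Z_2)=\omega(Z_3,Z_4)=\omega(Z_1,Z_3)=0$, while
$$\omega(Z_1,Z_4)=-\tfrac14\|yQ\|_2^2,\qquad\omega(Z_2,Z_3)=\tfrac18\|yQ\|_2^2.$$
So the matrix $\omega(Z_k,Z_l)$ is uniformly invertible for small $b$. We can therefore write
$$v=\sum_{k=1}^4a_kZ_k+\xi,\qquad a_k\in\mathbb R,\quad\omega(\xi,Z_k)=0,\qquad\|v\|_{H^1}\approx\sum|a_k|+\|\xi\|_{H^1}.$$

Pair (3.1) with each $Z_l$. The terms $\omega(\xi_s,Z_l)=-b_s\omega(\xi,\partial_bZ_l)$, $\omega(\mathcal M\xi,Z_l)=-\omega(\xi,\mathcal MZ_l)$ and $\mu\,\omega(\Lambda\xi,Z_l)$ are all $\mathcal O$. Thus, with $'=d/ds$,
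$$a_1'=-a_4+\mathcal O,\quad a_2'=\mathcal O,\quad a_3'=2a_1+\mathcal O,\quad a_4'=-4b^2a_1-a_2+\mathcal O. \tag{3.3}$$
Substituting back gives $\xi_s=\mathcal M\xi-\mu\Lambda\xi+\mathcal O$.

*Step 2: the remainder.* We use a version of the mixed energy–virial method of [RS]. Let $\kappa$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large constant $M$, define a bounded radial function $\varphi$ and a vector field $X$ by
$$\varphi(0)=0,\qquad\nabla\varphi=\tfrac y2\kappa(|y|/M),\qquad X=y-2\nabla\varphi .$$
Then $X=0$ on $|y|\le M$, $|X|\le|y|$, and $|\nabla\operatorname{div}X|\le C/M$. The matrix $DX$ is symmetric and nonnegative. Also
$$\|e^{ib\varphi}Q_b-Q\|_{W^{1,\infty}}\le Cb/M+Cb^2.$$
Here and in this step, $C$ is independent of $M$.

Put $g=e^{ib\varphi}\xi=g_1+ig_2$, $Lg=L_+g_1+iL_-g_2$, and $\Lambda_X=X\cdot\nabla+\frac12\operatorname{div}X$. The equation for $\xi$ becomes
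$$g_s=-iLg-b\Lambda_Xg-\mu\Lambda g+e,$$
where
$$\|e\|_{H^1}\le(Cb/M+C_Mb^2)\|g\|_{H^1}+C_Mb^{10}\|v\|_{H^1}.$$

We have $H(g)'=2\langle Lg,g_s\rangle$, $\langle Lg,iLg\rangle=0$ and $|\langle Lg,\Lambda g\rangle|\le C\|g\|_{H^1}^2$. Integration by parts gives
$$\begin{aligned}\langle Lg,\Lambda_Xg\rangle={}&\int\sum_{k,l}\partial_kX_l\operatorname{Re}(\partial_k\bar g\,\partial_lg)+\frac12\int\nabla\operatorname{div}X\cdot\operatorname{Re}(g\nabla\bar g)\\&+\frac12\int(X\cdot\nabla Q^{p-1})(pg_1^2+g_2^2)\ \ge\ -\frac CM\|g\|_{H^1}^2 .\end{aligned}$$

The conditions $\omega(\xi,Z_k)=0$ make the three scalar products in Fact A of size $O_M(b\|g\|_2)$. Hence $H(g)\ge\frac c2\|g\|_{H^1}^2$ for $b$ small. Fixing $M$ large and then $T$ small, we obtain
$$H(g)'\le2bH(g)+C_Mb^{10}\|v\|_{H^1}H(g)^{1/2}. \tag{3.4}$$

*Step 3: conclusion.* Let
$$\mathcal N=2b|a_1|+|a_4|+\frac{|a_2|}{2b}+b^4|a_3|+H(g)^{1/2}.$$
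This function is locally Lipschitz, and $b^4\|v\|_{H^1}\lesssim\mathcal N\lesssim b^{-1}\|v\|_{H^1}$. By (2.2), (3.3) and (3.4), almost everywhere
$$\mathcal N'\le2b|a_4|+4b^2|a_1|+|a_2|+2b^4|a_1|+bH(g)^{1/2}+Cb^5\mathcal N\le\Big(-2\frac{\lambda_s}\lambda+Cb^3\Big)\mathcal N.$$
With $\ell=\ell(|t|)$, (2.1) gives $\int_{s(t')}^{s(t)} b^3ds\lesssim\ell/(\log\ell)^2$ and $\lambda(t')^2/\lambda(t)^2\lesssim(|t'|/|t|)\log\ell$. Therefore
$$\|w(t)\|_t\lesssim(\log\ell)^6\,e^{C\ell/(\log\ell)^2}\,\frac{|t'|}{|t|}\,\|w(t')\|_{t'},$$
which implies the claim. ∎

## 4. Norms for the nonlinear problem

On $\mathbb R^n$ let $\|g\|_{\Sigma^k}=\|g\|_{H^k}+\||\cdot|^kg\|_2$, for integers $k$. We use three standard facts.

* The groups $e^{it\Delta_x}$ and $e^{it(\Delta_x+\mathcal A)}$ are bounded on $\Sigma^k$ for $|t|\le1$.
* $\|gh\|_{\Sigma^k}\lesssim\|g\|_\infty\|h\|_{\Sigma^k}+\|h\|_\infty\|g\|_{\Sigma^k}$.
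* $\|g\|_\infty^2\lesssim\|g\|_2\|g\|_{\Sigma^k}$ if $k\ge n$.

In Sections 4 and 5, $\Sigma^k=\Sigma^k(\mathbb R^d)$ with $k\ge2$. Constants may depend on $k$.

**Lemma 4.** *There is $B=B(k)$ such that the norms*
$$\|g\|_{Y(t)}=\|g\|_t+e^{-Bs(t)}\|g\|_{\Sigma^k}$$
*have the following properties, where $\ell=\ell(|t|)$ and $K=K(|t|)$.*

(a) $\|U(t)\|_{Y(t)}\lesssim1$.

(b) $\|S(t,t')g\|_{Y(t)}\lesssim K^{1/10}(|t'|/|t|)\|g\|_{Y(t')}$ *for* $t'\le t$.

(c) $\|g\|_\infty\lesssim\ell\lambda^{-d/2}\|g\|_{Y(t)}$ *and* $\|g_1\cdots g_p\|_{Y(t)}\lesssim\ell^5|t|^{-1}\prod_j\|g_j\|_{Y(t)}$.

(d) $\|U(t+h)-U(t)\|_{Y(t)}\lesssim K^{1/10}h/|t|$ *for* $0\le h\le|t|/K$.

*Proof.* Since $\|f(U)\|_{\Sigma^k}\lesssim\lambda^{-2}\|U\|_{\Sigma^k}$, Gronwall's inequality gives $\|U\|_{\Sigma^k}\lesssim e^{Cs}$. This proves (a) for $B\ge C$.

For $w(t)=S(t,t')g$ we have
$$\|f'(U)w\|_{\Sigma^k}\lesssim\lambda^{-2}\big(\|w\|_{\Sigma^k}+\|U\|_{\Sigma^k}\|w\|_\infty\big)\lesssim\lambda^{-2}\big(\|w\|_{\Sigma^k}+e^{Cs}\|w\|_2\big).$$
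Gronwall's inequality gives, for some $C'=C'(k)$,
$$\|w(t)\|_{\Sigma^k}\lesssim e^{C'(s(t)-s(t'))}\|g\|_{\Sigma^k}+e^{C's(t)}\sup_{[t',t]}\|w\|_2 .$$
With $B\ge C'$, Proposition 3 now gives (b).

Splitting the Fourier integral at $|\xi|=e^{Bs}$ gives the Brezis–Gallouët bound [BG]
$$\|v\|_\infty\lesssim s^{1/2}\|v\|_{H^1}+e^{-Bs}\|v\|_{H^2}.$$
Apply it to $v=\lambda^{d/2}g(\lambda\,\cdot)$ and use $s^{1/2}\lesssim\ell$. This is the first part of (c). The second part follows from $\|gh\|_Y\lesssim\|g\|_\infty\|h\|_Y+\|h\|_\infty\|g\|_Y$ and $\lambda^{-2}\lesssim\ell/|t|$.

Finally, $\partial_tU$ solves the linearized equation, so $\|\partial_tU(t)\|_{Y(t)}\lesssim K^{1/10}/|t|$. On $[t,t+h]$ the function $s$ varies by $O(\ell/K)=O(1)$, and $\lambda$, $K$ and $|t|$ vary by bounded factors. The norms $Y$ are thus uniformly equivalent there, and (d) follows by integration. ∎

For the dependence on $z$ we use Gevrey norms, which allow compactly supported cutoffs. If $Z$ is a norm on functions of $x$, put
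$$|g|_{Z,\nu}=\sum_{\alpha\in\mathbb N^m}\frac{\nu^{|\alpha|}}{(\alpha!)^2}\sup_z\|\partial_z^\alpha g(\cdot,z)\|_Z .$$
For a scalar function of $z$ we write $|g|_\nu$. By Leibniz's rule, every real-multilinear estimate in $x$ carries over to these norms with the same constant. Since $\sup_{j\ge0}(j+2)^4\theta^j\lesssim(1-\theta)^{-4}$ for $0<\theta<1$, we also have
$$|\mathcal Ag|_{Z,\nu'}\lesssim\nu^{-2}(1-\nu'/\nu)^{-4}|g|_{Z,\nu}\qquad(0<\nu'<\nu). \tag{4.1}$$

## 5. One step of the staircase

All functions in this section are radial in $x$ and smooth in $z$. Approximate solutions are continuous and piecewise $C^1$ in time. None of the constructions depends on $k$.

We first show how to make an error vanish rapidly at $t=0$ without enlarging its support in $z$. This is a quantitative Borel summation.

**Lemma 5.** *Let $0<\nu,\tau<1$, and let $\Gamma\subset\mathbb R^m$ be compact. Suppose that on $[-\tau,0]$ the error $\mathcal R(v)$ vanishes for $z\notin\Gamma$, and that*
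$$M_k=1+\sup_t|v|_{\Sigma^k,2\nu},\qquad\eta_k=\sup_t|\mathcal R(v)|_{\Sigma^k,2\nu}$$
*are finite for all $k$. Put $t_n=e^{-n}\tau$ for $n\ge0$.*

*There is a function $q$, vanishing for $t\le-\tau$ and for $z\notin\Gamma$, such that $|q|_{\Sigma^k,\nu}$ and $|\mathcal R(v+q)|_{\Sigma^k,\nu}$ are bounded on each interval $t_{n+1}\le|t|\le t_n$. Moreover, there is $C_k$, independent of $v,\nu,\tau,n$, such that the condition*
$$C_k\,t_n^{1/2}\big((n+1)^4\nu^{-2}+M_k^{p-1}+\eta_k\big)\le1 \tag{5.1}$$
*implies, on that interval,*
$$|q|_{\Sigma^k,\nu}\lesssim\eta_k,\qquad|\mathcal R(v+q)|_{\Sigma^k,\nu}\lesssim\eta_k\,e^{(1+\ell(\tau))^2/2}\,e^{-\ell(|t|)^2/4}. \tag{5.2}$$

*Proof.* Let $\Phi(q)=\mathcal R(v)+\mathcal Aq+f(v+q)-f(v)$, so that $\mathcal R(v+q)=(i\partial_t+\Delta_x)q+\Phi(q)$. Define
$$q_0=0,\qquad q_{j+1}(t)=-i\int_t^0e^{i(t-t')\Delta_x}\Phi(q_j)(t')\,dt'.$$
Then $(i\partial_t+\Delta_x)q_{j+1}=-\Phi(q_j)$. All operations are local in $z$, so each $q_j$ vanishes for $z\notin\Gamma$. By (4.1), each $q_j$ has finite norms at every radius less than $2\nu$.

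Take a smooth $\vartheta$ with values in $[0,1]$, equal to $1$ on $[0,1/e]$ and to $0$ on $[1,\infty)$. Set $\vartheta_n(t)=\vartheta(|t|/t_n)$ and
$$q=\sum_{n\ge0}\vartheta_n\,(q_{n+1}-q_n).$$
On $t_{n+1}\le|t|\le t_n$ we have $q=q_n+\vartheta_n(q_{n+1}-q_n)$, and
$$\mathcal R(v+q)=i\vartheta_n'(q_{n+1}-q_n)+(1-\vartheta_n)[\Phi(q)-\Phi(q_{n-1})]+\vartheta_n[\Phi(q)-\Phi(q_n)]. \tag{5.3}$$
Here $\Phi(q_{-1})$ means $0$. This proves boundedness on each interval.

Now assume (5.1). Work with suprema over $[-t_n,0]$ and with the radii $\nu_j=2\nu-j\nu/(n+2)$, $0\le j\le n+2$. On the unit ball, $\Phi$ is Lipschitz from radius $\nu_j$ to radius $\nu_{j+1}$, with constant
$$\lesssim(n+1)^4\nu^{-2}+M_k^{p-1}\le t_n^{-1/2}/C_k.$$
If $C_k$ is large, induction shows that the iterates stay in the unit ball and that
$$|q_{j+1}-q_j|_{\Sigma^k,\nu_{j+1}}\le C\eta_k\,t_n^{1+j/2}\qquad(0\le j\le n).$$
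This gives the bound on $q$. Since $|\vartheta_n'|\lesssim1/t_n$, the expression (5.3) has norm $\lesssim\eta_kt_n^{n/2}\le\eta_ke^{-n^2/2}$. Finally, $\ell(|t|)\le n+1+\ell(\tau)$, so $\ell(|t|)^2\le2n^2+2(1+\ell(\tau))^2$. This gives (5.2). ∎

Write $U_\delta(t)=U(t-\delta)$.

**Proposition 6.** *Fix $C_0$ and $c_0\in(0,1)$. There is $\delta_*\in(0,T]$ with the following property. For $0<\delta\le\delta_*$, put*
$$\ell=\ell(\delta),\qquad K=K(\delta),\qquad\nu=c_0K^{-2},\qquad D=U_{\delta-\delta/K}-U_\delta.$$
*Let $\chi(z)$ be real, with $|\chi|_{4\nu}\le C_0$. Suppose that $\chi$ takes only the values $0$ and $1$ outside a compact set $\Gamma$.*

*Then there is a function $w$ on $[-T,0)$, equal to $\chi D$ if $z\notin\Gamma$ or $t\le-K^{-5}$, with these properties.*

(a) *For $k=2$, $|w(t)|_{Y(t-\delta),\nu}\lesssim K^{-1/2}$, uniformly in $\delta$ and $\chi$.*

(b) *For all $k$ and $N$, both $|w(t)|_{\Sigma^k,\nu}$ and $e^{Ns(t)}|\mathcal R(U_\delta+w)(t)|_{\Sigma^k,\nu}$ are bounded on $[-T,0)$.*

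(c) *For all $k$ and $N$ there is $\delta(k,N)>0$, independent of $\chi$, such that for $\delta\le\delta(k,N)$,*
$$|\mathcal R(U_\delta+w)(t)|_{\Sigma^k,\nu}\le\delta^{1/2}e^{-Ns(t)}\qquad(-T\le t<0).$$

*Proof.* Put $\sigma=\delta+|t|$, $\tau_1=K^{-5}$, $\tau_2=e^{-\ell^2}$ and $n=\lceil\ell^5\rceil$. For small $\delta_*$ we have $\tau_2<\tau_1<T$.

*Construction.* Let
$$\mathcal L=i\partial_t+\Delta_x+f'(U_\delta),\qquad \mathcal Q(h)=f(U_\delta+h)-f(U_\delta)-f'(U_\delta)h.$$
Since $\mathcal LD+\mathcal Q(D)=0$ and $\chi$ is real,
$$\mathcal R(U_\delta+\chi D+r)=\mathcal Lr+F(r),\qquad F(r):=\mathcal A(\chi D+r)+\mathcal Q(\chi D+r)-\chi\mathcal Q(D).$$
On $[-\tau_1,0]$ define
$$r_0=0,\qquad r_{j+1}(t)=i\int_{-\tau_1}^tS(t-\delta,t'-\delta)F(r_j)(t')\,dt',$$
where the factor $i$ is applied before the real-linear operator $S$. That is, $r_{j+1}$ is the solution of
$$\mathcal Lr_{j+1}=-F(r_j),\qquad r_{j+1}(-\tau_1)=0.$$
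Extend $r_j$ by zero to $t\le-\tau_1$. By induction, $r_j$ and $F(r_j)$ vanish for $z\notin\Gamma$.

The function $v=U_\delta+\chi D+r_n$ satisfies
$$\mathcal R(v)=\begin{cases}F(0),&t<-\tau_1,\\F(r_n)-F(r_{n-1}),&t>-\tau_1.\end{cases} \tag{5.4}$$
For each $k$, both $v$ and $\mathcal R(v)$ are bounded in $|\cdot|_{\Sigma^k,2\nu}$ up to $t=0$. Indeed, the delays are positive and only finitely many iterations occur. Apply Lemma 5 with $\tau=\tau_2$, and set
$$w=\chi D+r_n+q.$$
For fixed $\delta$ and $k$, condition (5.1) holds for all large indices. By (2.3), $e^{-\ell(|t|)^2/4}\lesssim_Ne^{-Ns(t)}$. This proves (b).

Now fix $k$ and let $\delta$ be small depending on $k$. Write $Y=Y(t-\delta)$.

*The interval $[-\tau_1,0]$.* Lemma 4(d) gives
$$\|D(t)\|_Y\lesssim K^{-9/10}\delta/\sigma\qquad(-T\le t\le0).$$
For $0\le j\le n+1$, put $\nu_j=4\nu-2\nu j/(n+1)$ and
$$[r]_j=\sup_{-\tau_1\le t\le0}\frac\sigma\delta\,|r(t)|_{Y,\nu_j},\qquad a(t)=n^4K^4+\ell^5K^{-1/2}\frac\delta{\sigma^2}.$$
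The polynomial $\mathcal Q(h)$ vanishes to second order at $h=0$. So (4.1) and Lemma 4(a),(c) give
$$|F(0)(t)|_{Y,\nu_1}\lesssim a(t)K^{-9/10}\delta/\sigma\qquad(-T\le t\le0). \tag{5.5}$$
They also give, whenever $[r]_j,[\tilde r]_j\le K^{-1/2}$,
$$|F(r)-F(\tilde r)|_{Y,\nu_{j+1}}\lesssim a(t)\,|r-\tilde r|_{Y,\nu_j}. \tag{5.6}$$

By Lemma 4(b), the propagator costs only $K^{1/10}$ in the norm weighted by $\sigma/\delta$. Moreover,
$$K^{1/10}\int_{-\tau_1}^0a(t)\,dt\le n^4K^{-9/10}+\ell^5K^{-2/5}\longrightarrow0\qquad(\delta\to0).$$
Hence induction gives, for $0\le j<n$,
$$[r_{j+1}-r_j]_{j+1}\le\tfrac12K^{-1/2}e^{-2j},\qquad[r_{j+1}]_{j+1}\le K^{-1/2}. \tag{5.7}$$

Passing from $Y$ to $\Sigma^k$ costs at most $e^{Bs(-\delta)}\le e^{C\ell\log\ell}$. Since $n\ge\ell^5$, (5.4), (5.6) and (5.7) give, on $(-\tau_1,0]$,
$$|v|_{\Sigma^k,2\nu}\le e^{C\ell\log\ell},\qquad|\mathcal R(v)|_{\Sigma^k,2\nu}\le e^{-\ell^5}. \tag{5.8}$$
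As $\tau_2=e^{-\ell^2}$, condition (5.1) now holds for every index. Thus $|q|_{\Sigma^k,\nu}\lesssim e^{-\ell^5}$. Together with (5.7) and the bound on $D$, this proves (a), once $\delta_*$ is small enough for $k=2$.

Use (5.2) for $|t|\le\tau_2$ and (5.8) for $\tau_2\le|t|<\tau_1$. In both cases,
$$|\mathcal R(U_\delta+w)(t)|_{\Sigma^k,\nu}\lesssim e^{-\ell^5+\ell^4}e^{-\ell(|t|)^2/4}\lesssim_N\delta\,e^{-Ns(t)}.$$

*The interval $[-T,-\tau_1]$.* Here $\sigma\ge K^{-5}$. By (5.4) and (5.5),
$$|\mathcal R(U_\delta+w)(t)|_{\Sigma^k,\nu}\lesssim\delta K^{10}e^{Bs(t)}.$$
By (2.3),
$$s(t)\le s(-K^{-5})\lesssim\log K\,\log\log K\lesssim\ell/(\log\ell)^{1/2}.$$
So $K^{10}e^{(B+N)s(t)}\le\delta^{-o(1)}$ uniformly on this interval. The estimates on the two intervals prove (c). ∎

## 6. Proof of Theorem 1

From now on, $\Sigma^k$ without a Gevrey radius means $\Sigma^k(\mathbb R^{d+m})$.

### The staircase

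Fix $\psi\ge0$, supported in the unit ball of $\mathbb R^m$, with $\int\psi=1$ and $\|\partial^\alpha\psi\|_1\le C^{|\alpha|+1}(\alpha!)^2$. Write $\psi_\rho=\rho^{-m}\psi(\cdot/\rho)$. There are $c_0\in(0,1)$ and $C_0$ such that
$$|\mathbf 1_\Omega*\psi_\rho|_{4c_0\rho}\le C_0$$
for every measurable $\Omega$ and every $\rho>0$. Use these constants in Proposition 6.

Take a small $\delta_0\le\delta_*$, and define
$$K_j=K(\delta_j),\qquad\delta_{j+1}=\delta_j-\delta_j/K_j,\qquad\rho_j=K_j^{-2}\qquad(j\ge0).$$
Then $\ell(\delta_{j+1})-\ell(\delta_j)\ge1/K_j$. Also $K$ changes by a bounded factor when $\ell$ changes by $1$. So only $O(K(e^{-n}))$ indices $j$ have $\ell(\delta_j)\in[n,n+1]$. It follows that $\delta_j\to0$ and
$$\sum_j\rho_j\lesssim\sum_{n\ge2}e^{-n/(\log n)^{3/2}}<\infty.$$
Since $\delta_j^{1/2}\rho_j^{-k}\lesssim_k\rho_j$, we also have
$$\sum_j\delta_j^{1/2}\rho_j^{-k}<\infty\quad\text{for every }k. \tag{6.1}$$

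Put $\rho_{-1}=1$, $R_j=4\sum_{l\ge j}\rho_l$ and $d_E(z)=\operatorname{dist}(z,E)$. For $j\ge-1$ let
$$\chi_j=\mathbf 1_{\{d_E\le R_{j+1}+2\rho_j\}}*\psi_{\rho_j},\qquad\Gamma_j=\{R_{j+1}+\rho_j\le d_E\le R_j-\rho_j\}.$$
The compact sets $\Gamma_j$ are disjoint. We have $\chi_j=1$ where $d_E\le R_{j+1}+\rho_j$, and $\chi_j=0$ where $d_E\ge R_j-\rho_j$.

For $j\ge0$, let $w_j$ be given by Proposition 6 for $(\delta_j,\chi_j,\Gamma_j)$, and put $\mathcal R_j=\mathcal R(U_{\delta_j}+w_j)$.

For the outer edge, apply Lemma 5 to $\chi_{-1}U_{\delta_0}$ with $\tau=T$, $\nu=c_0$ and $\Gamma=\Gamma_{-1}$. Call the corrected function $w_{-1}$, and put $\mathcal R_{-1}=\mathcal R(w_{-1})$. As in Proposition 6(b), both $w_{-1}$ and $e^{Ns}\mathcal R_{-1}$ are bounded in every $\Sigma^k$.

Define
$$W=\sum_{j\ge-1}w_j.$$
On a compact subinterval of $[-T,0)$, all but finitely many terms equal $\chi_j(U_{\delta_{j+1}}-U_{\delta_j})$. These have $\Sigma^k$ norm $O(\delta_j\rho_j^{-k})$ there. By (6.1), the series converges in $C([-T,0);\mathcal S)$.

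The sum telescopes, and gives
$$W=\begin{cases}w_{-1},&d_E>R_0,\\U_{\delta_j}+w_j,&R_{j+1}<d_E\le R_j,\ j\ge0,\\U,&z\in E.\end{cases} \tag{6.2}$$
Away from the sets $\Gamma_j$, each partial sum is locally an exact solution independent of $z$. So the error of the partial sum up to $J$ is $\sum_{j\le J}\mathcal R_j$. In the limit, $\mathcal R(W)=\sum_j\mathcal R_j$.

All supports in $z$ lie in one bounded set. Hence $\|\mathcal R_j\|_{\Sigma^k}\lesssim\rho_j^{-k}|\mathcal R_j|_{\Sigma^k,c_0\rho_j}$. Given $k$ and $N$, use Proposition 6(c) and (6.1) for large $j$, and part (b) for the finitely many others. We obtain
$$\|\mathcal R(W)(t)\|_{\Sigma^k}\lesssim_{k,N}e^{-Ns(t)}\quad\text{for all }k,N. \tag{6.3}$$
By (6.2), Proposition 6(a), Lemma 4(c) and (2.3),
$$\|W(t)\|_\infty\lesssim\lambda(t)^{-d/2}. \tag{6.4}$$
Duhamel's formula, (6.3), (6.4) and Gronwall's inequality then give $\|W(t)\|_{\Sigma^k}\lesssim e^{C_ks(t)}$.

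### The exact solution

Equation (1.2) is locally well posed in $\Sigma^k$ for $k\ge d+m$. A solution continues as long as its $L^\infty$ norm is bounded. Both statements follow from the standard facts in Section 4.

Let $T_n\uparrow0$. Solve (1.2) backward from $u_n(T_n)=W(T_n)$, and put $h_n=u_n-W$. As long as $\|h_n\|_\infty\le1$, (6.4) gives
$$\|f(W+h_n)-f(W)\|_2\lesssim\lambda^{-2}\|h_n\|_2$$
and, for $k\ge d+m$,
$$\|f(W+h_n)-f(W)\|_{\Sigma^k}\lesssim\lambda^{-2}\big(\|h_n\|_{\Sigma^k}+\|W\|_{\Sigma^k}\|h_n\|_\infty\big)\lesssim\lambda^{-2}\big(\|h_n\|_{\Sigma^k}+e^{2C_ks}\|h_n\|_2\big).$$
The first inequality and (6.3) yield
$$\|h_n(t)\|_2\le\int_t^{T_n}e^{C(s(t')-s(t))}\|\mathcal R(W)(t')\|_2\,dt'\lesssim_Ne^{-Ns(t)}$$
for every $N$. Insert this in the second inequality and apply Gronwall's inequality backward once more. We get
$$\|h_n(t)\|_{\Sigma^k}\lesssim_{k,N}e^{-Ns(t)}\quad\text{for all }k,N, \tag{6.5}$$
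uniformly in $n$.

Choose $T_0\le T$ so small that (6.5), with $k=d+m$ and $N=1$, forces $\|h_n(t)\|_\infty\le\frac12$ for $t\ge-T_0$. By continuity, $u_n$ exists on $[-T_0,T_n]$ and satisfies (6.5) there.

For $n'>n$ and $t\le T_n$, the $L^2$ difference estimate gives
$$\|u_n(t)-u_{n'}(t)\|_2\le e^{Cs(T_n)}\|h_{n'}(T_n)\|_2.$$
By (6.5), the right side tends to $0$ as $n\to\infty$, uniformly in $n'$. Interpolating with the higher bounds, $u_n$ converges in every $\Sigma^k$, locally uniformly in time. The limit $u\in C([-T_0,0);\mathcal S)$ solves (1.2). By (6.5) and (2.3),
$$\|u(t)-W(t)\|_{\Sigma^k}\lesssim_{k,N}|t|^N\quad\text{for all }k,N. \tag{6.6}$$

### The three assertions

By (6.6), it suffices to check the assertions for $W$. In assertion 3, time derivatives of $u$ are then controlled by the equation.

Assertion 1 follows from (6.4), the identity $W=U$ for $z\in E$, Lemma 2 and (2.1).

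For assertion 2, (6.2) and Proposition 6(a) give $\|\nabla_xW(t)\|_2\lesssim\lambda(t)^{-1}$. For the lower bound, let $j$ be the first index with $\delta_j\le|t|$. For small $|t|$ we have $\delta_j\ge|t|/2$. For $l\ge j$, Proposition 6(a) gives
$$\|\nabla_x(U_{\delta_l}+w_l)(t,\cdot,z)\|_{L^2_x}\approx\lambda(t-\delta_l)^{-1}\approx\lambda(t)^{-1}.$$
So $\|\nabla_xW(t,\cdot,z)\|_{L_x^2}\gtrsim\lambda(t)^{-1}$ whenever $d_E(z)\le R_j$. That set has measure at least $c\rho_j^m=|t|^{o(1)}$. Assertion 2 follows from (2.1).

Finally, on $\{d_E\ge r\}$ only finitely many $w_j$ are nonzero. Each is bounded in every $\Sigma^k$ up to $t=0$. This proves assertion 3. ∎
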